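\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\pprod}{\operatorname{prod}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\KK}{\mathcal K}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\sh}[1]{\langle #1\rangle}

\title{Artin groups are quasi-lattice ordered}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that irreducible fractions are unique in every Artin group, so that the Artin monoid always defines a quasi-lattice order. We also disprove Dehornoy's conjectured extension of this statement to multifractions of arbitrary depth.
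\end{abstract}

\section{Introduction}

Let $\Gamma$ be a Coxeter graph, with finite vertex set $S$ and Coxeter matrix $(m_{s,t})_{s,t\in S}$. Write $\pprod(a,b;m)$ for the alternating product $aba\cdots$ with $m$ factors. The generators $\sigma_s$, $s\in S$, and the relations
\[
\pprod(\sigma_s,\sigma_t;m_{s,t})=\pprod(\sigma_t,\sigma_s;m_{s,t})\qquad(s\ne t,\ m_{s,t}<\infty)
\]
present both the \emph{Artin group} $G_\Gamma$ and the \emph{Artin monoid} $G_\Gamma^+$. Paris \cite{Par} proved that the natural homomorphism $G_\Gamma^+\to G_\Gamma$ is injective. We order $G_\Gamma$ by setting $g\le h$ if $g^{-1}h\in G_\Gamma^+$.

For $f\in G_\Gamma^+$, let $L(f)$ (resp.\ $R(f)$) be the set of $s\in S$ such that $\sigma_s$ is a left (resp.\ right) divisor of $f$ in $G_\Gamma^+$. A fraction $a^{-1}b$, with $a,b\in G_\Gamma^+$, is \emph{irreducible} if $L(a)\cap L(b)=\emptyset$. Our main result is as follows.

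\begin{theorem}\label{main}
Let $\Gamma$ be any Coxeter graph.
\begin{enumerate}
\item[(1)] If two irreducible fractions $a^{-1}b$ and $c^{-1}d$ represent the same element of $G_\Gamma$, then $a=c$ and $b=d$ in $G_\Gamma^+$.
\item[(2)] Any two elements of $G_\Gamma$ which have a common upper bound have a least one.
\end{enumerate}
\end{theorem}

Paris' theorem is the case $a=c=1$ of (1). Part (2) says that $(G_\Gamma,G_\Gamma^+)$ is \emph{quasi-lattice ordered} in the sense of Nica \cite{Nic}. For two elements of $G_\Gamma^+$ it follows from \cite{BS} and \cite{Par}. For arbitrary elements it was known in spherical type (see \cite{BS} and \cite{Del}), in the right-angled case (see \cite{CL}), and in type FC (as a consequence of \cite{Deh1}). The general case is recorded as an open question in \cite{LL} and \cite{Li}; as explained in \cite{Li}, it is equivalent to the Toeplitz condition for $G_\Gamma^+\subset G_\Gamma$. The recent preprints \cite{OA1} and \cite{OA2} settle the $K(\pi,1)$ conjecture and the word problem for all Artin groups. They work with fractions only inside spherical subgroups, and we make no use of them.

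Dehornoy \cite{Deh2} placed these statements in a sequence. A \emph{multifraction} of \emph{depth} $n$ is a sequence $f_1/f_2/\cdots/f_n$ of elements of $G_\Gamma^+$. It represents the element $f_1f_2^{-1}f_3f_4^{-1}\cdots$ of $G_\Gamma$, and it is \emph{trivial} if every $f_i$ is $1$. It is \emph{irreducible} if:
\begin{itemize}
\item $R(f_1)\cap R(f_2)=\emptyset$;
\item for even $i$ with $2\le i<n$, no $\sigma_s$ with $s\in L(f_{i+1})$ has a common right multiple with $f_i$;
\item for odd $i$ with $3\le i<n$, no $\sigma_s$ with $s\in R(f_{i+1})$ has a common left multiple with $f_i$.
\end{itemize}
This means that none of Dehornoy's reduction rules applies. Conjecture~A of \cite{Deh2} asserts that reduction is \emph{semi-convergent} for every Artin monoid: each multifraction which represents $1$ reduces to a trivial one. Reduction terminates, so this amounts to saying that an irreducible multifraction which represents $1$ is trivial. It is shown in \cite{Deh2} that the case of depth $2$ is the embedding of the monoid in the group, and that the case of depth $4$ is the uniqueness of irreducible fractions. We prove that the conjecture holds up to depth $5$, and that it fails in general.

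\begin{theorem}\label{multi}
(1) For every Coxeter graph, an irreducible multifraction of depth at most $5$ which represents $1$ is trivial.

(2) There are a Coxeter graph with $19$ vertices and a nontrivial irreducible multifraction of depth $13$ which represents $1$. In particular, Conjecture~A of \cite{Deh2} is false.
\end{theorem}

Appending entries equal to $1$ gives counterexamples in every larger depth. The depths $6,\dots,12$ remain undecided. So does Property~H of \cite{DG}, which is equivalent to a weaker, ``padded'' form of semi-convergence (see \cite{DHR}).

Our proof of Theorem~\ref{main} does not assume Paris' theorem, but it follows the plan of \cite{Par}, with a categorical action in place of the linear representation. Say that $\Gamma$ is of \emph{small type} if $m_{s,t}\in\{2,3\}$ whenever $s\neq t$. In that case $G_\Gamma$ acts on a category of complexes, which we describe in Section~3 together with a class of objects $\UU$. In Section~4 we show that an irreducible fraction $g=a^{-1}b$ satisfies
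\[
\UU\cap g\,\UU=a^{-1}\UU ,
\]
and that the right hand side determines $a$. In Section~5 we pass to arbitrary Coxeter graphs by the folding of \cite{Cri} and \cite{Par}.

The action comes from \cite{KS}, \cite{ST} and \cite{HK}. The idea of reading the divisors of a positive element in the extreme degrees of a complex is due to Brav and Thomas \cite{BT}. It was developed by Jensen \cite{Jen}, who deduced a new proof of Paris' theorem from it, and by Licata and Queffelec \cite{LQ}. Lemmas~\ref{detect} and~\ref{separate} below are variants of their results. What we add is the intersection formula above.

Theorem~\ref{multi} is proved in Section~6, with two verifications left to Section~7. The counterexample depends only on Section~2 and can be checked by hand.

\section{Preliminaries}

This section recalls standard facts on Artin monoids and root systems (see \cite{BS}, \cite{Mic} and \cite{Hum}), and derives from them some tests for divisibility. Reversing words is an anti-automorphism of $G_\Gamma^+$ and of $G_\Gamma$. Hence each statement has a mirror image, which we use freely.

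All expressions of an element $f\in G_\Gamma^+$ have the same length $l(f)$ and involve the same set $\Supp(f)\subset S$ of generators. The next proposition is from \cite{BS}.

\begin{proposition}\label{BS}
The monoid $G_\Gamma^+$ is cancellative. If $f,g\in G_\Gamma^+$ have a common right multiple, then they have a least one, $f\vee g$, and $\Supp(f\vee g)=\Supp(f)\cup\Supp(g)$. If $s\ne t$ and $m_{s,t}<\infty$, then $\sigma_s\vee\sigma_t=\pprod(\sigma_s,\sigma_t;m_{s,t})$.
\end{proposition}

Let $W$ be the Coxeter group of $\Gamma$. For $w\in W$ with reduced expression $s_1\cdots s_l$, put $\tau(w)=\sigma_{s_1}\cdots\sigma_{s_l}$. The elements $\tau(w)$ are called \emph{simple}. If $X\subset S$ generates a finite subgroup $W_X$, with longest element $w_X$, we put $\Delta_X=\tau(w_X)$. For the next proposition see \cite{Mic}, or \cite[Sec.~2]{Par}.

\begin{proposition}\label{simple}
Every factor of a simple element is simple. If two simple elements have a common right multiple, then their least common right multiple is simple.
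\end{proposition}

Let $\alpha_s$, $s\in S$, be the simple roots of the canonical representation of $W$. The bilinear form is given by $\sh{\alpha_s,\alpha_t}=-2\cos(\pi/m_{s,t})$, and $s$ acts by $\xi\mapsto\xi-\sh{\alpha_s,\xi}\alpha_s$. Let $\Phi_w$ be the finite set of positive roots $\beta$ such that $w^{-1}\beta$ is negative. If $w=s_1\cdots s_l$ is reduced, then $\Phi_w$ consists of the roots $s_1\cdots s_{i-1}\alpha_{s_i}$. Moreover, $s\in L(\tau(w))$ if and only if $\alpha_s\in\Phi_w$.

\begin{definition}
Let $f\in G_\Gamma^+$ and $s\in S$. We say that $f$ \emph{blocks $s$ on the left} if $\sigma_s$ and $f$ have no common right multiple. In that case, for every $g\in G_\Gamma^+$, the element $fg$ blocks $s$ on the left and $s\notin L(fg)$. Blocking \emph{on the right} is the mirror notion.
\end{definition}

\begin{lemma}\label{tests}
Let $f,g\in G_\Gamma^+$, $s,t\in S$, and $w\in W$.
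\begin{enumerate}
\item[(B1)] If $m_{s,t}=\infty$, and $\sigma_t$ occurs in some expression of $f$ with no $\sigma_s$ before it, then $f$ blocks $s$ on the left.
\item[(B2)] If some $\beta\in\Phi_w$ satisfies $\sh{\beta,\alpha_s}\le-2$, then $\tau(w)$ blocks $s$ on the left.
\item[(B3)] Suppose $\sigma_sf=f\sigma_t$ and $s\notin L(f)$. Then $s\in L(fg)$ if and only if $t\in L(g)$, and $fg$ blocks $s$ on the left if and only if $g$ blocks $t$ on the left.
\item[(B4)] If $s\in L(fg)\setminus L(f)$, then $L(g)$ meets $\Supp(f)\cup\{s\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(B1) No defining relation involves both $\sigma_s$ and $\sigma_t$, and the two sides of a relation involve the same generators. So the first letter from $\{\sigma_s,\sigma_t\}$ in a positive word depends only on the element represented. For a right multiple of $f$ this letter is $\sigma_t$.

(B2) Otherwise $\sigma_s\vee\tau(w)=\tau(v)$ for some $v\in W$, by Proposition~\ref{simple}, and $\Phi_v$ contains $\alpha_s$ and $\beta$. Since $\sh{\beta,\alpha_s}\le-2$, the dihedral group generated by the two corresponding reflections produces infinitely many roots $\lambda\alpha_s+\mu\beta$ with $\lambda,\mu\ge0$. They all lie in $\Phi_v$, which is finite: a contradiction.

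(B3) The element $f\sigma_t$ is a common right multiple of $\sigma_s$ and $f$, and $f$ is not. Hence $\sigma_s\vee f=f\sigma_t$, and the first assertion follows by cancellation. Applying it to all right multiples of $g$ gives the second.

(B4) Write $\sigma_s\vee f=f\rho$. Then $\rho\ne1$ is a left divisor of $g$, and $\Supp(\rho)\subset\Supp(f)\cup\{s\}$.
\end{proof}

In the situation of (B3) or of its mirror image, we say that $s$ \emph{crosses $f$ and becomes $t$}, omitting the last words if $t=s$. For instance, $s$ crosses $f$ if $m_{s,r}=2$ for all $r\in\Supp(f)$.

\section{The action}

In this section and the next one, $\Gamma$ is of small type. Triangles are allowed.

The \emph{zigzag algebra} $Z$ of $\Gamma$ is the graded $\mathbf Q$-algebra with the following basis:
\begin{itemize}
\item in degree $0$, orthogonal idempotents $e_s$, $s\in S$, with sum $1$;
\item in degree $1$, an element $(s|t)\in e_sZe_t$ for each ordered pair with $m_{s,t}=3$;
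\item in degree $2$, an element $z_s\in e_sZe_s$ for each $s\in S$.
\end{itemize}
One has $(s|t)(t|s)=z_s$, and all other products of two basis elements of positive degree vanish. Let $P_s=Ze_s$, and let $P_s\sh n$ be this module with its generator placed in degree $n$. The morphisms $P_s\sh n\to P_t\sh{n'}$ are given by the elements of $e_sZe_t$ of degree $n-n'$.

Let $\KK$ be the homotopy category of bounded cochain complexes of finite direct sums of modules $P_s\sh n$. A complex is \emph{minimal} if the components of its differential are given by elements of $Z_{>0}$. By splitting off contractible summands, one sees that every object of $\KK$ is isomorphic to a minimal complex.

Let $T_s:\KK\to\KK$ be the tensor product with the complex of bimodules $Ze_s\otimes_{\mathbf Q}e_sZ\to Z$, where the map is the multiplication and $Z$ is in cohomological degree $0$. For the next proposition see \cite[Prop.~2.4 and Thm.~2.5]{KS}, \cite[Sec.~4.6]{HK} and \cite[Sec.~2]{ST}; arbitrary Coxeter graphs are treated in \cite[Prop.~5.3]{HL}.

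\begin{proposition}\label{action}
The functor $T_s$ is an exact autoequivalence of $\KK$ commuting with $\sh1$. Its inverse is the tensor product with the dual complex $Z\to Ze_s\otimes_{\mathbf Q}e_sZ\sh{-2}$. The $T_s$ satisfy the defining relations of $G_\Gamma$ up to isomorphism.
\end{proposition}

So $\sigma_s\mapsto T_s$ defines an action of $G_\Gamma$ on the isomorphism classes of objects of $\KK$. The definitions give
\begin{equation}\label{twist}
\begin{gathered}
T_s^{\pm1}P_s\cong P_s\sh{\pm2}[\pm1],\qquad T_t^{\pm1}P_s\cong P_s\quad\text{if } m_{s,t}=2,\\
T_tP_s\cong(P_t\sh1\to P_s),\qquad T_t^{-1}P_s\cong(P_s\to P_t\sh{-1})\quad\text{if } m_{s,t}=3.
\end{gathered}
\end{equation}
In the second line $P_s$ is in cohomological degree $0$, and the maps are nonzero, hence unique up to a scalar. Thus $T_t^{\pm1}P_s\cong(T_s^{\mp1}P_t)\sh{\pm1}[\pm1]$, that is,
\begin{equation}\label{braid}
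T_s^{\pm1}T_t^{\pm1}P_s\cong P_t\sh{\pm1}[\pm1]\quad\text{if } m_{s,t}=3.
\end{equation}

\begin{definition}
A summand $P_s\sh j$ in cohomological degree $d$ has \emph{level} $j+d$. Let $\UU_n$ (resp.\ $\VV_n$) be the class of objects isomorphic to a complex all of whose summands have level $\le n$ (resp.\ $\ge n$). We put
\[
\UU=\UU_{-1},\qquad \VV=\VV_1 .
\]
\end{definition}

The shift $\sh1$ raises levels by one and the shift $[1]$ lowers them by one. Hence, for $g\in G_\Gamma$, the classes $g\,\UU$ and $g\VV$ are stable under $\sh d[d]$ for all $d\in\mathbf Z$, and $g\,\UU$ is stable under $[1]$. Note also that a nonzero component of the differential of a minimal complex never raises the level.

\begin{lemma}\label{classes}
(1) The classes $\UU_n$ and $\VV_n$, hence all their translates by $G_\Gamma$, are closed under extensions.

(2) $\VV_{n+1}$ is the class of objects $Y$ such that $\Hom(X,Y)=0$ for all $X\in\UU_n$.

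(3) For $f\in G_\Gamma^+$ one has $\UU\subset f\,\UU$ and $\VV\subset f^{-1}\VV$.
\end{lemma}

\begin{proof}
(1) If $X\to Y\to X'\to X[1]$ is a distinguished triangle, then $Y$ is isomorphic to the cone of a chain map $X'[-1]\to X$. The summands of this cone are those of $X$ and $X'$.

(2) There is no nonzero morphism $P_s\sh j\to P_t\sh{j'}$ with $j<j'$, so $\Hom(\UU_n,\VV_{n+1})=0$. Conversely, let $Y\notin\VV_{n+1}$ be minimal. Among its summands of least level choose one, $Q$, of largest cohomological degree. Then $Q\in\UU_n$, and the differential vanishes on $Q$, so the inclusion $Q\to Y$ is a chain map. It is not null-homotopic, because the differential of $Y$ takes its values in $Z_{>0}Y$.

(3) An object of $\UU$ is an iterated extension of objects $P_s\sh j[-d]$ of level $\le-1$, and $T_t^{-1}$ sends these into $\UU$, by \eqref{twist}. Hence $T_t^{-1}\UU\subset\UU$, by (1). Likewise $T_t\VV\subset\VV$.
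\end{proof}

In particular, by (2), the object $P_s$ lies neither in $\UU$ nor in $\VV$. The point of the next lemma is that $s$ does not depend on $f$.

\begin{lemma}\label{top}
Let $X$ be an object of $\KK$ which is not in $\UU$. There exists $s\in S$ such that, for all $f\in G_\Gamma^+$,
\[
X\in f\,\UU\quad\Longrightarrow\quad P_s\in f\,\UU .
\]
\end{lemma}

\begin{proof}
Take $X$ minimal, and let $n\ge0$ be the largest level of its summands. Each $f\,\UU$ is stable under $[n]$, so we may replace $X$ by $X[n]$ and assume $n=0$. Among the summands of level $0$ choose one, $Q=P_s\sh{-d}[-d]$, whose cohomological degree $d$ is least. A nonzero component of the differential with target $Q$ would come from a summand of level $\ge0$ in degree $d-1$, and there is no such summand. So the projection $X\to Q$ is a chain map. Its kernel $X'$ lies in $\UU_0$, and we have a distinguished triangle
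\[
X\to Q\to X'[1]\to X[1].
\]
By Lemma~\ref{classes}, $X'[1]\in\UU\subset f\,\UU$. If $X\in f\,\UU$, it follows that $Q\in f\,\UU$, and therefore $P_s\in f\,\UU$.
\end{proof}

\section{Uniqueness}

We keep the notation of Section~3 and prove the following.

\begin{theorem}\label{small}
Part (1) of Theorem~\ref{main} holds if $\Gamma$ is of small type.
\end{theorem}

\begin{lemma}\label{detect}
Let $f\in G_\Gamma^+$ and $s\in S$.

(1) $P_s\in f\,\UU$ if and only if $s\in L(f)$.

(2) $P_s\in f^{-1}\VV$ if and only if $s\in R(f)$.
\end{lemma}

\begin{proof}
(1) If $f=\sigma_sf_1$, then $T_s^{-1}P_s\in\UU\subset f_1\UU$, so $P_s\in f\,\UU$. We prove the converse by induction on $l(f)$. Suppose $P_s\in f\,\UU$. Then $f\ne1$, and we write $f=\sigma_tf_1$. We may assume $t\ne s$, and we have $T_t^{-1}P_s\in f_1\UU$.

\emph{Case 1:} $m_{s,t}=2$. Then $P_s\in f_1\UU$. By induction $s\in L(f_1)$, hence $s\in L(f)$.

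\emph{Case 2:} $m_{s,t}=3$. By \eqref{twist} there is a distinguished triangle $T_t^{-1}P_s\to P_s\to P_t\sh{-1}\to$. Since $P_t\sh{-1}\in\UU\subset f_1\UU$, we get $P_s\in f_1\UU$. By induction $f_1=\sigma_sf_2$. Then $T_s^{-1}T_t^{-1}P_s\in f_2\UU$, so $P_t\in f_2\UU$, by \eqref{braid}. By induction again $f_2=\sigma_tf_3$. Hence $f=\sigma_t\sigma_s\sigma_tf_3=\sigma_s\sigma_t\sigma_sf_3$.

(2) If $f=f_1\sigma_s$, then $T_sP_s\in\VV\subset f_1^{-1}\VV$, so $P_s\in f^{-1}\VV$. Conversely, suppose $P_s\in f^{-1}\VV$. As before, we may assume $f=f_1\sigma_t$ with $t\ne s$, and then $T_tP_s\in f_1^{-1}\VV$. If $m_{s,t}=2$ we conclude by induction. If $m_{s,t}=3$, the triangle $P_t\sh1\to P_s\to T_tP_s\to$ gives $P_s\in f_1^{-1}\VV$, so $f_1=f_2\sigma_s$. Then \eqref{braid} gives $P_t\in f_2^{-1}\VV$, so $f=f_3\sigma_t\sigma_s\sigma_t$ and $s\in R(f)$.
\end{proof}

\begin{lemma}\label{separate}
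Let $a,c\in G_\Gamma^+$. If $a^{-1}\UU=c^{-1}\UU$, then $a=c$.
\end{lemma}

\begin{proof}
By Lemma~\ref{classes}(2) we have $a^{-1}\VV_0=c^{-1}\VV_0$, and a shift gives $a^{-1}\VV=c^{-1}\VV$. So $R(a)=R(c)$, by Lemma~\ref{detect}. If this set is empty, then $a=c=1$. Otherwise $a=a_1\sigma_s$ and $c=c_1\sigma_s$ for some $s$. Applying $T_s$ we obtain $a_1^{-1}\UU=c_1^{-1}\UU$, and we conclude by induction on $l(a)$.
\end{proof}

\begin{lemma}\label{meet}
Let $a,b\in G_\Gamma^+$. If $L(a)\cap L(b)=\emptyset$, then $a\,\UU\cap b\,\UU=\UU$.
\end{lemma}

\begin{proof}
Both classes contain $\UU$. Suppose that they share an object $X\notin\UU$. By Lemma~\ref{top} they share some $P_s$, and then $s\in L(a)\cap L(b)$, by Lemma~\ref{detect}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{small}]
Let $g\in G_\Gamma$ be represented by the irreducible fractions $a^{-1}b$ and $c^{-1}d$. By Lemma~\ref{meet},
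\[
a^{-1}\UU=\UU\cap g\,\UU=c^{-1}\UU ,
\]
so $a=c$, by Lemma~\ref{separate}. Then $b$ and $d$ have the same image in $G_\Gamma$. Hence $b^{-1}\UU=d^{-1}\UU$, and $b=d$ by the same lemma.
\end{proof}

\section{The general case}

Let $\Gamma$ now be arbitrary. We use the graph $\tilde\Gamma$ of small type constructed in \cite[Sec.~5]{Par}, following \cite{Cri}.

Let $N\ge1$ be a common multiple of the numbers $m_{s,t}-1$ with $3\le m_{s,t}<\infty$. The vertex set of $\tilde\Gamma$ is a disjoint union of sets $I(s)$, $s\in S$, each with $2N$ elements and containing no edge. For $s\ne t$, the bipartite graph on $I(s)\sqcup I(t)$ is as follows.
\begin{itemize}
\item If $m_{s,t}=2$, it has no edge.
\item If $3\le m_{s,t}<\infty$, it is a disjoint union of paths with $m_{s,t}-1$ vertices. (Two oppositely coloured paths use $m_{s,t}-1$ vertices from each side.)
\item If $m_{s,t}=\infty$, it is a disjoint union of $N$ cycles of length $4$.
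\end{itemize}
Put $\phi(\sigma_s)=\prod_{i\in I(s)}\sigma_i$. By \cite[Lem.~5.8]{BS}, for $s\neq t$ and $m_{s,t}<\infty$ one has
\begin{equation}\label{fold}
\pprod(\phi(\sigma_s),\phi(\sigma_t);m_{s,t})=\Delta_{I(s)\cup I(t)} .
\end{equation}
So $\phi$ defines compatible homomorphisms $G_\Gamma^+\to G_{\tilde\Gamma}^+$ and $G_\Gamma\to G_{\tilde\Gamma}$. We need to know that it preserves irreducible fractions.

\begin{proposition}\label{descents}
For all $f\in G_\Gamma^+$ one has $L(\phi(f))=\bigcup_{s\in L(f)}I(s)$. In particular, $\phi$ is injective on $G_\Gamma^+$.
\end{proposition}

\begin{proof}
We first check that $\pprod(\phi(\sigma_s),\phi(\sigma_t);j)$ is simple for all $s\ne t$ and all integers $0\le j\le m_{s,t}$. If $m_{s,t}<\infty$, this follows from \eqref{fold}. If $m_{s,t}=\infty$, it suffices to consider one cycle, with vertices $i_1,i_2\in I(s)$ and $i_3,i_4\in I(t)$. In its Coxeter group put $u=i_1i_2$ and $v=i_3i_4$, and let $\lambda=\alpha_{i_1}+\alpha_{i_2}$ and $\mu=\alpha_{i_3}+\alpha_{i_4}$. Then
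\[
u\lambda=-\lambda,\qquad u\mu=\mu+2\lambda,\qquad v\mu=-\mu,\qquad v\lambda=\lambda+2\mu .
\]
So $\pprod(u,v;j)$ sends the sum of the two simple roots of the next factor to $(j+1)\lambda+j\mu$. The symmetry $i_1\leftrightarrow i_2$, $i_3\leftrightarrow i_4$ exchanges the images of these two roots, hence both images are positive. Therefore each new factor raises the length by $2$, as required.

The inclusion $\supset$ in the proposition is clear. We prove the other one by induction on $l(f)$. Suppose that $i\in I(s)\cap L(\phi(f))$ and $s\notin L(f)$. Choose $t\in L(f)$, and write $f=wf_1$, where $w=\pprod(\sigma_t,\sigma_s;j)$ and $j$ is maximal. Then $1\le j<m_{s,t}$. Write $\{s,t\}=\{r,r'\}$, where $\sigma_r$ is the last letter of $w$. By maximality, $r'\notin L(f_1)$.

The element $\phi(\sigma_s)\phi(w)$ is simple, so it has no factor $\sigma_i^2$, and thus $i\notin L(\phi(w))$. Both $\sigma_i$ and $\phi(w)$ are left divisors of $\phi(f)$. Hence $\sigma_i\vee\phi(w)=\phi(w)\rho$, where $\rho\ne1$ is a left divisor of $\phi(f_1)$. Take $i'\in L(\rho)$. By Proposition~\ref{BS}, $i'\in I(r)\cup I(r')$. By Proposition~\ref{simple}, $\phi(w)\sigma_{i'}$ is simple, so $i'\notin I(r)$. Thus $i'\in I(r')\cap L(\phi(f_1))$, and by induction $r'\in L(f_1)$: a contradiction.

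Finally, if $\phi(f)=\phi(g)$, then $L(f)=L(g)$. Cancelling a common first letter, we get $f=g$ by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(1) The fractions $\phi(a)^{-1}\phi(b)$ and $\phi(c)^{-1}\phi(d)$ represent the same element of $G_{\tilde\Gamma}$, and they are irreducible by Proposition~\ref{descents}. Theorem~\ref{small} gives $\phi(a)=\phi(c)$ and $\phi(b)=\phi(d)$. Hence $a=c$ and $b=d$.

(2) After a left translation, the two elements are $1$ and $g$. The existence of a common upper bound means that $g=ab^{-1}$ with $a,b\in G_\Gamma^+$, and by cancelling we may assume $R(a)\cap R(b)=\emptyset$. Then $a=gb$ is a common upper bound. Let $c=gd$ be another one, with $c,d\in G_\Gamma^+$. Write $c=c_0e$ and $d=d_0e$, with $R(c_0)\cap R(d_0)=\emptyset$. Then $ab^{-1}=c_0d_0^{-1}$, and the mirror image of (1) gives $c_0=a$. Hence $a\le c$.
\end{proof}

\section{Multifractions}

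\begin{proof}[Proof of Theorem~\ref{multi}(1)]
Appending entries equal to $1$ preserves irreducibility, so we may assume that the multifraction is $f_1/\cdots/f_5$. Let $g_i$ be the element represented by $f_1/\cdots/f_i$. Then
\[
1\le g_1\ge g_2\le g_3\ge g_4\le g_5=1 .
\]
By Theorem~\ref{main}, $g_2$ and $g_4$ have a least common upper bound $g$, and $g\le g_1$, $g\le g_3$. So $g_2^{-1}g$ is a common left divisor of $f_2$ and $f_3$. Irreducibility at $i=2$ forces $g=g_2$. Thus $g_4\le g_2$, and $f_4=(g_4^{-1}g_2)f_3$ is a left multiple of $f_3$. Irreducibility at $i=3$ now gives $R(f_4)=\emptyset$, so $f_4=f_3=1$. Irreducibility at $i=4$ then gives $f_5=1$. Finally $f_1=f_2$ and $R(f_1)\cap R(f_2)=\emptyset$, so $f_1=f_2=1$.
\end{proof}

We turn to the counterexample, and from now on we write $s$ for $\sigma_s$. The idea is to find a product which admits almost no reduction and contains a generator $k$, although its value in the group can be written without $k$. We take two copies of this product. Their values commute, but the letter $k$ of each copy prevents the other copy from cancelling with its inverse.

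Let $\Lambda$ be the Coxeter graph with nine vertices $a,b,k,x,p,q,u,r,v$ and labels
\begin{gather*}
m_{x,a}=m_{x,b}=m_{x,k}=m_{q,u}=m_{r,v}=3,\qquad m_{b,q}=m_{a,r}=4,\qquad m_{p,x}=6,\\
m_{p,s}=\infty\quad\text{for } s\in\{a,b,q,u,r,v\},
\end{gather*}
all other labels being $2$. Let $\Lambda'$ be a second copy of $\Lambda$; a prime denotes the corresponding vertex or element of this copy. Let $\Gamma$ consist of $\Lambda$, $\Lambda'$ and one more vertex $y$, with
\[
m_{k,s'}=m_{s,k'}=\infty\quad\text{for all vertices $s$ of $\Lambda$},\qquad m_{y,p}=\infty,
\]
all other new labels being $2$.

The sets $X_1=\{x,b,q,u\}$ and $X_2=\{x,a,r,v\}$ are of type $F_4$, and $X_3=\{a,r,v\}$ is of type $B_3$. In these types the longest element acts by $-1$, so $\Delta_{X_i}$ commutes with the generators in $X_i$. Put $\delta=quq$ and $\varepsilon=rvr$, and define the simple elements
\[
\begin{array}{lll}
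U_1=(x\delta)^{-1}\Delta_{X_1},\qquad&U_2=(x\varepsilon)^{-1}\Delta_{X_2},\qquad&U_3=\varepsilon^{-1}\Delta_{X_3},\\[2pt]
V_1=b^{-1}\Delta_{X_1},&V_2=a^{-1}\Delta_{X_2},&V_3=a^{-1}\Delta_{X_3}.
\end{array}
\]
Finally, put
\[
\begin{array}{lll}
c_1=xpxpx\cdot k,\qquad&c_2=pxpxp\cdot axk\cdot U_1,\qquad&c_3=V_2\cdot k\cdot V_1,\\[2pt]
c_4=U_2\cdot kxb,&c_5=U_3\cdot xbkx,&h=V_3\cdot bx\delta .
\end{array}
\]
Note that $k$ occurs in every $c_i$, and that neither $k$ nor $p$ occurs in $h$. The next two lemmas are direct computations, which we postpone to Section~7.

\begin{lemma}\label{identity}
In $G_\Gamma$ one has $c_1^{-1}c_2\,c_3^{-1}c_4\,c_5^{-1}=p\,h^{-1}$.
\end{lemma}

\begin{lemma}\label{blocked}
(1) $L(c_2)=\{p\}$.

(2) $c_2$ blocks every element of $R(c_3)$ on the right.

(3) $c_3$ blocks every element of $L(c_4)$ on the left.

(4) $c_4$ blocks every element of $R(c_5)$ on the right.
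\end{lemma}

Only the labels of $\Lambda$ enter the proofs, so both lemmas also hold with primes.

\begin{proof}[Proof of Theorem~\ref{multi}(2)]
Consider the multifraction
\[
f_1/\cdots/f_{13}\;=\;h'\,/\,c_1yp'\,/\,c_2\,/\,c_3\,/\,c_4\,/\,c_1'c_5\,/\,c_2'\,/\,c_3'\,/\,c_4'\,/\,c_5'\,/\,h\,/\,p\,/\,y .
\]
Let $g=ph^{-1}$ and $g'=p'h'^{-1}$. By Lemma~\ref{identity}, it represents
\[
g'^{-1}\cdot y^{-1}\cdot g\cdot g'\cdot g^{-1}\cdot y .
\]
The words $ph^{-1}$ and $p'h'^{-1}$ involve neither $k$ nor $k'$. So $g'$ commutes with $g$ and with $y$, and this product is $1$. We now check irreducibility at each position $i$.

\smallskip\noindent
\emph{Case $i=1$.} The elements $h'$ and $c_1yp'$ have disjoint supports.

\smallskip\noindent
\emph{Cases $i=2,6$.} We have $pc_1=c_1p$, and $p\notin L(c_1)$ because no relation applies to the word $xpxpxk$. So $p$ crosses $c_1$. By (B1), $yp'$ blocks $p$ on the left, hence so does $c_1yp'$. Likewise $p'$ crosses $c_1'$, and $c_5$ blocks $p'$ on the left because it contains $k$. Hence $c_1'c_5$ blocks $p'$ on the left. We conclude by Lemma~\ref{blocked}(1).

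\smallskip\noindent
\emph{Cases $i=3,4,7,8,9$.} These are parts (2), (3) and (4) of Lemma~\ref{blocked}.

\smallskip\noindent
\emph{Case $i=5$.} By (B1), $c_5$ blocks every vertex of $\Lambda'$ on the right, so $R(c_1'c_5)$ consists of vertices of $\Lambda$. By (B4), it follows that $R(c_1'c_5)=R(c_5)$. We conclude by Lemma~\ref{blocked}(4).

\smallskip\noindent
\emph{Cases $i=10,11,12$.} We apply (B1). The element $c_5'$ contains $k'$, so it blocks every vertex of $\Lambda$ on the left. The element $h$ contains $b$ and not $p$, so it blocks $p$ on the right. Finally, $p$ blocks $y$ on the left.
\end{proof}

\section{Two lemmas}

Both proofs use the following consequences of the defining relations:
\begin{equation}\label{cross}
\begin{array}{lll}
x\cdot axk=axk\cdot a,\qquad&x\cdot kxb=kxb\cdot k,\qquad&k\cdot xbkx=xbkx\cdot b,\\[2pt]
k\cdot axk=axk\cdot x,&b\cdot kxb=kxb\cdot x,&b\cdot xbkx=xbkx\cdot k .
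\end{array}
\end{equation}

\begin{proof}[Proof of Lemma~\ref{identity}]
Since $m_{p,x}=6$ and $m_{p,k}=2$, we have $c_1^{-1}\cdot pxpxp=p\,k^{-1}x^{-1}$. From $x^{-1}ax=axa^{-1}$ and $k^{-1}xk=xkx^{-1}$ we get
\[
k^{-1}x^{-1}\cdot axk=(ax)\,k\,(ax)^{-1}.
\]
The definitions and \eqref{cross} give
\[
U_1V_1^{-1}=\delta^{-1}x^{-1}b,\qquad V_2^{-1}U_2=a\,x^{-1}\varepsilon^{-1},\qquad kxb\cdot(xbkx)^{-1}=(xb)^{-1}k .
\]
Now $\delta$ commutes with $a,x,k$, the element $\varepsilon$ commutes with $b,x,k$, and $a,b,k$ commute pairwise. Hence
\begin{align*}
c_1^{-1}c_2c_3^{-1}c_4c_5^{-1}
&=p\cdot(ax)k(ax)^{-1}\cdot\delta^{-1}x^{-1}b\cdot k^{-1}\cdot ax^{-1}\varepsilon^{-1}\cdot(xb)^{-1}k\cdot U_3^{-1}\\
&=p\,\delta^{-1}\cdot axk\,M\,k\cdot\Delta_{X_3}^{-1},
\end{align*}
where
\[
M=(xax)^{-1}\,a\,k^{-1}\,b\,(xbx)^{-1}=(xa)^{-1}k^{-1}(bx)^{-1}=(b\cdot xkx\cdot a)^{-1}=(k\cdot bxa\cdot k)^{-1}.
\]
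Therefore $axk\,M\,k=ax\,(bxa)^{-1}=x^{-1}b^{-1}a$, and the product equals $p\,(bx\delta)^{-1}V_3^{-1}=ph^{-1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{blocked}]
We first collect the facts needed about the factors of the $c_i$.

Each $U_i$ and $V_i$ has the form $\Delta_Y^{-1}\Delta_X=\tau(w_Yw_X)$, with $Y\subset X=X_i$. Here $w_Yw_X$ is an involution, and $\Phi_{w_Yw_X}$ consists of the positive roots of $W_X$ which are not roots of $W_Y$. So this element is its own reverse, and both its sets $L$ and $R$ equal $X\setminus Y$. Each $s\in Y$ crosses it, from either side, and becomes $w_Ysw_Y$.

The root
\[
xarvara\,(\alpha_x)=2\alpha_x+3\alpha_a+2\sqrt2\,\alpha_r+\sqrt2\,\alpha_v
\]
of $W_{X_2}$ involves all of $X_2$, and its pairing with $\alpha_b$ and with $\alpha_k$ is $-2$. There is a similar root for $X_1$. Also, $\Phi_{pxpxp}$ contains $pxp\,(\alpha_x)=2\alpha_x+\sqrt3\,\alpha_p$, whose pairing with $\alpha_k$ is $-2$. By (B2), on both sides,
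\begin{equation}\label{gates}
U_2\text{ blocks $b$ and $k$},\qquad V_1\text{ blocks $a$ and $k$},\qquad pxpxp\text{ blocks }k .
\end{equation}

Finally, each of $pxpxp$, $axk$ and $kxb$ has a single expression, and the only expressions of $xbkx$ are $xbkx$ and $xkbx$. This gives the second hypothesis of (B3) for the crossings used below.

\smallskip\noindent
(1) We have $c_2=pxpxp\cdot axk\cdot U_1$. It blocks $a,b,q,u$ on the left by (B1), and $k$ by \eqref{gates}. The letter $x$ crosses $pxpxp$, and $x$ then crosses $axk$ and becomes $a$, which is not in $\Supp(U_1)$. So $L(c_2)=\{p\}$.

\smallskip\noindent
(2) We read $c_3=V_2\cdot k\cdot V_1$ from the right. The letters $a$ and $k$ are blocked by $V_1$. The letter $b$ crosses $V_1$ and $k$, and is not in $\Supp(V_2)$. So $R(c_3)\subset\{x,q,u,r,v\}$.

Now we read $c_2$ from the right. It contains $p$ but neither $r$ nor $v$, so it blocks $r$ and $v$, by (B1). The letters $q$ and $u$ cross $U_1$ and become $u$ and $q$, which are blocked by $pxpxp\cdot axk$, by (B1). The letter $x$ crosses $U_1$, then crosses $axk$ and becomes $k$, which is blocked by $pxpxp$.

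\smallskip\noindent
(3) We read $c_4=U_2\cdot kxb$ from the left. The letters $b$ and $k$ are blocked by $U_2$. The letters $x,r,v$ cross $U_2$ and become $x,v,r$, none of which is in $L(kxb)=\{k\}$. So $L(c_4)=\{a\}$.

Reading $c_3$ from the left, $a$ crosses $V_2$ and $k$, and is blocked by $V_1$.

\smallskip\noindent
(4) We read $c_5=U_3\cdot xbkx$ from the right. The letters $b,k,r,v$ cross $xbkx$ and become $k,b,r,v$, none of which is in $R(U_3)=\{a\}$. Suppose $a\in R(c_5)$. The least common left multiple of $a$ and $x$ is $xa\cdot x$, so $xa$ is a right divisor of $U_3\,xbk$. Since $a$ crosses $bk$, we get $a\in R(U_3\,x)$. For the same reason as before, $xa$ is then a right divisor of $U_3$. This is impossible, as $x\notin\Supp(U_3)$. So $R(c_5)=\{x\}$.

Reading $c_4$ from the right, $x$ crosses $kxb$ and becomes $b$, which is blocked by $U_2$.
\end{proof}

\end{document}
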